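\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\inr}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\genus}{genus}

\begin{document}

\title{Smooth Jordan curves bounding embedded minimal surfaces of infinite genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we show that there is a $C^\infty$ Jordan curve in $\R^3$ which bounds an embedded, oriented minimal surface of finite area and infinite genus. The total curvature of the curve can be taken less than $4\pi+\e$, for any $\e>0$. Moreover, the handles can be made to accumulate on any prescribed nonempty, closed, nowhere dense set of parameters, so that the boundary singular set may have positive length. The main step is a version of the horn surgery of Bourni and Coskunuzer which adds a handle to a minimal surface while moving its boundary arbitrarily little in the $C^\infty$ topology.

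As an application, we prove that every Jordan curve in $\R^3$ is a uniform limit of smooth curves bounding embedded minimal surfaces of infinite genus.
\end{abstract}

\maketitle

\section{Introduction}

The solutions of the Plateau problem found by Douglas \cite{Do} and Rad\'o \cite{Ra} are disks. Once the topological type is left free, one has to ask how complicated a minimal surface spanning a Jordan curve can be. In 1956, Fleming \cite{Fl} gave a rectifiable curve in $\R^3$ whose least area surface has infinite genus. In 1979, Hardt and Simon \cite{HS} proved that this does not happen for smooth curves: an oriented area minimizing surface with smooth boundary is smooth up to the boundary, and so it has finite genus.

For minimal surfaces which do not minimize area, much less is known. Allard \cite{Al} proved regularity at boundary points of density $1/2$. Ekholm, White and Wienholtz \cite{EWW} showed that the density at the boundary is less than $3/2$ when the curve has total curvature less than $4\pi$, and they deduced embeddedness and regularity theorems for such curves. These results leave open the following question. \emph{Can a smooth Jordan curve in $\R^3$ bound an embedded minimal surface of finite area and infinite genus?}

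There have been several results in nearby settings. Gulliver and Hildebrandt \cite{GH} found a system of three circles which spans minimal surfaces of arbitrarily large finite genus. Recently, Bernstein and Ketover \cite{BK} showed that a great circle in $S^3$ bounds embedded nonorientable minimal surfaces of unbounded finite genus. The closest result is due to De Lellis, De Philippis and Hirsch \cite{DDH}. They constructed a smooth curve bounding an area minimizing surface of infinite topology in $\R^4$, for a Riemannian metric close to the Euclidean one. Their surface is calibrated, and by \cite{HS} it has no analogue in codimension one. As far as we know, no example with smooth boundary was known in $\R^3$.

In this paper, we answer the question affirmatively. For any $\e>0$, we construct a $C^\infty$ Jordan curve $\Gamma\subset\R^3$ of total curvature less than $4\pi+\e$ which bounds an embedded, oriented minimal surface of finite area and infinite genus (Theorem \ref{main}). We also prescribe the set of points of $\Gamma$ where the surface fails to be smooth. It can be a single point, or a Cantor set of positive length (Corollary \ref{fat}). Hence, for embedded minimal surfaces in $\R^3$, boundary regularity does not even hold almost everywhere.

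The strategy comes from the work of Bourni and Coskunuzer \cite{BC}. Their \emph{horn surgery} attaches two thin bridges to a curve, and this forces a thin handle to appear in the spanning surface. They observe that infinitely many such surgeries, each much smaller than the previous one, give a rectifiable curve bounding a surface of infinite genus. They also point out that the surgery is small only in the $C^0$ topology. We keep their scheme, and we replace the bridges by an operation which is small in $C^\infty$ (Lemma \ref{horn}). It is performed at a point where the boundary curve touches another sheet of the surface. Points of this kind are also where the topology accumulates in \cite{DDH}.

A smooth curve looks straight at small scales, so the new handle has to be modeled on a minimal surface bounded by a straight line. We use an explicit embedded annulus with this property, which joins a half-plane to a plane at any prescribed angle (Lemma \ref{model}). Then, we insert a small copy of it without moving the boundary (Lemma \ref{glue}). This is a gluing argument in weighted spaces, of the kind developed by Kapouleas \cite{Ka} and by Mazzeo, Pacard and Pollack \cite{MPP}. We need no nondegeneracy assumption on the given surface, because we move the obstruction into a part of the surface which is later discarded.

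Finally, in Section \ref{applications}, we show that the curves bounding embedded minimal surfaces of infinite genus are dense in the $C^0$ topology (Theorem \ref{dense}).

\section{Preliminaries}

In this section, we fix the terminology and state two known theorems. They are needed only in Section \ref{applications}.

\begin{defn}\label{bounds}
Let $\Gamma\subset\R^3$ be a smooth oriented Jordan curve. We say that $\Gamma$ \emph{bounds} the embedded minimal surface $\Sigma$ if $\Sigma$ is connected, oriented and properly embedded in $\R^3\setminus\Gamma$, has finite area, and satisfies $\partial[\![\Sigma]\!]=[\![\Gamma]\!]$ as currents. The \emph{singular set} of $\Sigma$ consists of the points of $\Gamma$ near which $\overline\Sigma$ is not a smooth embedded surface with boundary $\Gamma$.
\end{defn}

\begin{thm}\label{HS}\cite{HS}
Every smooth Jordan curve in $\R^3$ is the boundary of a compact, connected, oriented, smoothly embedded minimal surface.
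\end{thm}

The next statement is a special case of the Mergelyan theorem for minimal surfaces.

\begin{thm}\label{mergelyan}\cite[Theorem 3.6.1]{AFL}
Let $B$ be a compact, possibly disconnected, smooth domain in an open Riemann surface. Let $\alpha$ be a smooth arc which meets $B$ only at its endpoints, transversally to $\partial B$. Let $X$ be a conformal minimal immersion of a neighborhood of $B$ into $\R^3$, extended along $\alpha$ as a smooth immersed arc. Then $X$ is a limit in $C^1(B\cup\alpha)$ of conformal minimal immersions of neighborhoods of $B\cup\alpha$.
\end{thm}

\noindent{\bf Convention:} Smooth means $C^\infty$, up to the boundary if there is one. All surfaces are oriented. We write $\nu$ for the unit normal and $A$ for the second fundamental form. The mean curvature is normalized so that its linearization under normal variations is the Jacobi operator $\Delta+|A|^2$.

\section{Horn Surgery in the Smooth Topology}

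In this section, we show how to add one handle to a minimal surface whose boundary touches its interior. We first describe the class of surfaces on which the operation can be repeated.

\begin{defn}\label{touch}
A \emph{touching surface} $(F,S,D,\iota,T)$ consists of the following.
\begin{itemize}
\item[(i)] A smooth minimal immersion $F:S\to\R^3$ of a compact connected surface with smooth boundary, a compact connected smooth domain $D\subset S$, and a diffeomorphism $\iota:S^1\to\partial D$.
\item[(ii)] A nonempty finite union $T\subsetneq S^1$ of disjoint closed arcs, such that $I=\iota(T)$ lies in $\inr S$ and the following holds. For each $p\in I$ there is exactly one point $p^*\in\inr D$ with $F(p^*)=F(p)$, and the tangent planes at $p$ and $p^*$ are distinct. No other two distinct points of $D$ have the same image.
\end{itemize}
We put $I^*=\{p^*:p\in I\}$. The embedding $\gamma=F\circ\iota$ is the \emph{boundary curve}.
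\end{defn}

The surface of interest is $F(D)$. The larger surface $S$ only serves to continue it across $I$.

We use the following coordinates near $I$. Let $W^*\subset\inr D$ be a neighborhood of $I^*$ which is embedded by $F$. Let $b$ be the signed distance to $F(W^*)$, which we also regard as a function on $S$ near $I$. By transversality $db\ne0$ along $I$. On each arc, we choose the sign so that $b$ increases into $D$. After extending the parameter $\theta$ of $\partial D$, we get coordinates $(\theta,b)$ near $I$ in which
\begin{equation}\label{coords}
D=\{b\ge b_0(\theta)\},\qquad b_0\ge0,\qquad \{b_0=0\}=T .
\end{equation}
The last two properties hold because a point of $D$ with $b=0$ is a double point.

\begin{lem}\label{stable}{\bf (Restoring the contact)}
Let $F$ be an immersion and $D$ a domain satisfying \eqref{coords} near $I$, and let $F_j\to F$ smoothly near $I\cup I^*$. Then there are neighborhoods $W$ of $I$ and $W^*$ of $I^*$, and diffeomorphisms $\Psi_j$ of $S$ converging smoothly to the identity, such that for large $j$
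\[
\{p\in\Psi_j(D)\cap W:\ F_j(p)\in F_j(W^*)\}=\Psi_j(I),
\]
and the two sheets are transversal there. The $\Psi_j$ can be supported in any given neighborhood of $I$.
\end{lem}

\begin{proof}
Define $b_j$ from $F_j$ in the same way that $b$ was defined from $F$. Then $b_j\to b$ smoothly near $I$, so $(\theta,b_j)$ are also coordinates there. Define $\Psi_j$ near $I$ by $(\theta,b_j)\circ\Psi_j=(\theta,b)$, and cut it off to the identity. Near $I$ we have $\Psi_j(D)=\{b_j\ge b_0(\theta)\}$. This set meets $\{b_j=0\}$ exactly in $\Psi_j(I)$.
\end{proof}

\begin{rmk}\label{stablermk}
If $F$ satisfies (ii) of Definition \ref{touch}, and in addition $F_j\to F$ in $C^1$ on $D$, then $F_j$ and $\Psi_j(D)$ satisfy (ii) for large $j$. Indeed, a sequence of pairs of distinct points with the same image cannot converge to the diagonal, since $F$ is an immersion. Hence it subconverges to a pair $\{p,p^*\}$, and the lemma applies.
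\end{rmk}

\subsection{The Model Handle}\

Fix $\phi\in(0,\pi)$, and let $\kappa=4(1+\cos\phi)\in(0,8)$. Let
\[
H=\{(x,t\cos\phi,t\sin\phi):x\in\R,\ t\ge0\},\qquad \nu_H=(0,-\sin\phi,\cos\phi).
\]
For $\zeta=u+iv\in\C\setminus\{\pm i\}$, put $w=\zeta^2+1$, and define $X=(X_1,X_2,X_3)$ by
\[
X_1=u+\kappa\re\frac\zeta w,\qquad
X_2=v\cos\phi+\kappa\im\frac\zeta w,\qquad
X_3=\sin\phi\left(v-2\log\left|\frac{\zeta+i}{\zeta-i}\right|\right).
\]
Let $M$ be the image of $\{v\ge0\}\setminus\{i\}$. It is one half of a complete surface of total curvature $-8\pi$. Such surfaces were classified by L\'opez \cite{Lo}, but we verify directly what we need. On $H$ and on the plane $\{z=0\}$, we write $r$ for the distance to the origin.

\begin{lem}\label{model}{\bf (The model handle)}
$M$ is a properly embedded minimal surface whose boundary is the $x$-axis. For some $R_0$, it is the union of a compact annulus $M_0$, the graph of a function $m_P$ over $\{z=0,\ r\ge R_0\}$, and the normal graph of a function $m_H$ over $H\cap\{r\ge R_0\}$. The function $m_H$ vanishes on the $x$-axis, and
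\begin{equation}\label{ends}
\begin{gathered}
m_P=-2\sin\phi\,\log r+O(1),\qquad |\nabla^jm_P|\le C_jr^{-j}\quad(j\ge1),\\
|\nabla^jm_H|\le C_jr^{-1-j}\quad(j\ge0).
\end{gathered}
\end{equation}
The normal of $M$ tends to $(0,0,1)$ on the first end, and to $\nu_H$ on the second.
\end{lem}

\begin{proof}
$X$ is harmonic. With $\xi=1/w$ and $Q=2\xi^2-\xi=(\zeta/w)'$, we have
\[
\Phi:=2\partial_\zeta X=\big(1+\kappa Q,\ -i(\cos\phi+\kappa Q),\ -i\sin\phi\,(1-4\xi)\big).
\]
Since $\kappa(1-\cos\phi)=4\sin^2\phi$, we get $\Phi_1^2+\Phi_2^2=\sin^2\phi\,(1+8Q)=-\Phi_3^2$. Also $\Phi_1-i\Phi_2=1-\cos\phi\ne0$. Hence $X$ is a conformal minimal immersion. The stereographic projection of its Gauss map is
\begin{equation}\label{gauss}
\frac{\Phi_3}{\Phi_1-i\Phi_2}=\frac{-i\sin\phi}{1-\cos\phi}\cdot\frac{\zeta^2-3}{\zeta^2+1}.
\end{equation}

Near $\zeta=i$, the functions $X_1+iX_2-\frac{\kappa}{2(\zeta-i)}$ and $X_3-2\sin\phi\log|\zeta-i|$ are smooth. Near $\zeta=\infty$, the difference $X-(u,v\cos\phi,v\sin\phi)$ is a smooth function of $1/\zeta$ which vanishes at $\infty$. On the real axis $X_2=X_3=0$, so $X$ maps this axis diffeomorphically onto the $x$-axis. These facts give the properness and the description of the ends.

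It remains to show that $X$ is injective on $\{v\ge0\}\setminus\{i\}$. We have
\[
X_1=u\Big(1+\kappa\frac{1+|\zeta|^2}{|w|^2}\Big),\qquad X_2=v\Big(\cos\phi+\kappa\frac{1-|\zeta|^2}{|w|^2}\Big).
\]
So $X_1$ has the sign of $u$, while $X_2$ and $X_3$ are even in $u$. Therefore, it suffices to show that $(X_2,X_3)$ is injective on $\{u\ge0,\ v>0\}\setminus\{i\}$ and omits the value $(0,0)$ there.

In the open quadrant $\im\xi<0$. Hence $\partial_uX_3=-4\sin\phi\,\im\xi>0$, and
\begin{align*}
\frac{\partial(X_2,X_3)}{\partial(u,v)}&=\sin\phi\,\im\big[(\cos\phi+\kappa Q)(1-4\bar\xi)\big]\\
&=\sin\phi\,\im\xi\,\Big(\frac\kappa2-4-8\kappa\big|\xi-\tfrac14\big|^2\Big)>0 .
\end{align*}
For fixed $v>0$, as $u$ goes from $0$ to $\infty$, the function $X_3/\sin\phi$ increases from $f(v)=v-2\log\big|\frac{v+1}{v-1}\big|$ to $v$. The function $f$ decreases from $0$ to $-\infty$ on $(0,1)$, and it increases from $-\infty$ to $\infty$ on $(1,\infty)$. So, for each $c\in\R$, the level set $\{X_3=c\sin\phi\}$ in the open quadrant is a graph over the interval $\{v>0:f(v)<c<v\}$. The points $iv$ with $v>0$ and $f(v)=c$ are endpoints of this graph. Since the Jacobian does not vanish, $X_2$ is strictly monotone along the graph, and this proves injectivity. When $c=0$, the graph has an end on which $v\to0$, and $X_2\to0$ there. Hence $X_2\neq0$ on this graph and at its endpoint on the imaginary axis.
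\end{proof}

The proof of the next lemma follows the method of Montiel and Ros \cite{MR}.

\begin{lem}\label{jacobi}
Let $\psi$ be a Jacobi field on $M$ which vanishes on $\partial M$ and satisfies $|\psi|\le Cr^{-3/2}$ on both ends. Then $\psi=0$.
\end{lem}

\begin{proof}
Extend $\psi$ to $\C\setminus\{\pm i\}$ by odd reflection. It is a bounded solution of $\Delta\psi+|\nabla\nu|^2\psi=0$. This equation is conformally invariant, and $\nu$ is smooth on the Riemann sphere, so $\psi$ extends smoothly to the sphere. Since $|\psi|\le C|\zeta-i|^{3/2}$, both $\psi$ and $d\psi$ vanish at $i$.

By \eqref{gauss}, $\nu$ has degree two, and its only ramification points are $0$ and $\infty$. Away from them, the metric $\sigma=\nu^*g_{S^2}=\lambda|d\zeta|^2$ has curvature $1$, and $\Delta_\sigma\psi+2\psi=0$. It follows that the $(2,0)$ part of the Hessian,
\[
\big(\psi_{\zeta\zeta}-(\log\lambda)_\zeta\,\psi_\zeta\big)\,d\zeta^2,
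\]
is holomorphic there. It has at most simple poles at $0$ and $\infty$. A nonzero meromorphic quadratic differential on the sphere has at least four poles, counted with multiplicity, so this one is zero. Thus $\nabla^2_\sigma\psi=-\psi\sigma$, which says that the vector $\psi\nu+d\nu(\nabla_\sigma\psi)$ is constant. It vanishes at $i$, and hence $\psi=0$.
\end{proof}

\subsection{A Gluing Principle for Touching Sheets}\

\begin{defn}\label{quad}
Let $F:S\to\R^3$ be a minimal immersion, and let $q\in\partial S$ and $q^*\in\inr S$ have the same image. We say that $F$ has a \emph{quadratic contact} at $(q,q^*)$ if there are $s>0$, $\phi\in(0,\pi)$, and a smooth chart $(x,y,z)$ of $\R^3$ centered at $F(q)$, such that the following hold.
\begin{itemize}
\item[(i)] The differentials $dx,dy,dz$ are orthonormal at the origin.
\item[(ii)] Near $q$ the surface is $H$, and near $q^*$ it is $\{z=-sx^2\}$.
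\item[(iii)] For one of the two choices of $\nu$, we have $\nu(q)=\nu_H$ and $\nu(q^*)=(0,0,1)$.
\end{itemize}
\end{defn}

We use $(x,t)$ as coordinates on $S$ near $q$, and $(x,y)$ near $q^*$. In both cases $r$ denotes their Euclidean norm. For small $\tau>0$, let $S_\tau$ be obtained from $S$ by removing the half-disk and the disk $\{r<R_0\tau\}$, and inserting the annulus $\tau M_0$, which we call the \emph{core}. By (iii) and Lemma \ref{model}, $S_\tau$ is oriented. Topologically, it is $S$ with one handle added. We identify $\partial S_\tau$ with $\partial S$ by using the coordinate $x$ on the core. Let $Z_\tau(\varrho)$ be the union of the core and the two regions $\{R_0\tau\le r\le\varrho\}$.

\begin{lem}\label{glue}{\bf (A gluing principle for touching sheets)}
Let $S$ be compact and connected, with smooth boundary, and let $F:S\to\R^3$ be a smooth minimal immersion with a quadratic contact at $(q,q^*)$. Let $U\subset\inr S$ be a nonempty open set whose closure misses $q$ and $q^*$. Then there is $r_1>0$ such that, for all small $\tau$, there are smooth immersions $F_\tau:S_\tau\to\R^3$ with the following properties.
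\begin{itemize}
\item[(i)] $F_\tau$ is minimal outside $\overline U$, and $F_\tau=F$ on the boundary.
\item[(ii)] $F_\tau\to F$ smoothly on compact subsets of $S\setminus\{q,q^*\}$, as $\tau\to0$.
\item[(iii)] In the chart, the image of the core, scaled by $1/\tau$, converges to $M_0$ in $C^2$. For $R_0\tau\le\varrho\le r_1$, the set $F_\tau(Z_\tau(\varrho))$ lies within $C\varrho$ of $F(q)$, and its area is at most $C\varrho^2$.
\item[(iv)] $F_\tau$ is injective on $Z_\tau(r_1)$.
\end{itemize}
\end{lem}

\begin{proof}
The constants in this proof do not depend on $\tau$.

\medskip\noindent{\it Step 1: An approximate solution.}
Choose $r_1<1/3$ so that the coordinates are valid for $r\le3r_1$, and these two regions miss $\overline U$. We call the regions $\{R_0\tau\le r\le3r_1\}$ the \emph{necks}. Let $\chi$ be a cutoff function which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and write $m^\tau=\tau m(\cdot/\tau)$.

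Define an immersion $F^0_\tau$ of $S_\tau$ as follows. On the core, it is the inclusion of $\tau M_0$ in the chart. On the necks, it is the graph of
\[
\chi(r/r_1)\,m_H^\tau\qquad\text{and}\qquad \chi(r/r_1)\,m_P^\tau-\big(1-\chi(r/(R_0\tau))\big)sx^2
\]
over $H$ and over $\{z=0\}$, respectively. Elsewhere it is $F$. Note that $F^0_\tau=F$ on the boundary.

Let $\rho_M$ be a positive smooth function on $M$ which equals $r$ on the ends. Define a smooth weight $\rho$ on $S_\tau$ to be $\tau\rho_M(\cdot/\tau)$ on the core, $r$ on the necks, and a fixed positive function elsewhere. Let $g$ be the metric induced by $F^0_\tau$, and put
\[
\hat g=\rho^{-2}g,\qquad L=\rho^2(\Delta_g+|A|^2)=\Delta_{\hat g}+\rho^2|A|^2,\qquad \|u\|_j=\|\rho^{-3/2}u\|_{H^j(\hat g)}.
\]
From now on, derivatives and integrals refer to $\hat g$. By \eqref{ends}, the surfaces $(S_\tau,\hat g)$ and their boundaries have uniformly bounded geometry. The quantities $\rho A$ and $d\log\rho$ are uniformly bounded, together with all their derivatives. Hence the local elliptic estimates and Sobolev inequalities hold with uniform constants.

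Let $\mathcal H_\tau$ be the mean curvature of $F^0_\tau$. We claim that
\begin{equation}\label{error0}
|\rho^2\mathcal H_\tau|\le C\big(\tau\rho+\tau|\log\tau|\,\rho^2\big),
\end{equation}
and that the same bound holds for its derivatives. On $Z_\tau(2R_0\tau)$, after scaling by $1/\tau$, the surface differs from $M$ by $O(\tau)$, and the ambient metric differs from $dx^2+dy^2+dz^2$ by $O(\tau)$. So $\rho^2\mathcal H_\tau=O(\tau^2)$ there. For $r\ge r_1$, the surface is an $O(\tau|\log\tau|)$ perturbation of $F$.

For $2R_0\tau\le r\le r_1$, the surface is the graph of $f_0+m$, where $(f_0,m)$ is $(0,m_H^\tau)$ or $(-sx^2,m_P^\tau)$. In the chart, the mean curvature of the graph of a function $f$ has the form $a^{ij}(p,\partial f)f_{ij}+a(p,\partial f)$. Here $p$ is the point of the graph, and the coefficients are smooth. This expression vanishes for $f=f_0$. Also $a^{ij}(0,\partial m)m_{ij}=0$, since $M$ is minimal. Subtracting these two identities, and using $|p|+|\partial f_0|\le Cr$, we get
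\[
|\mathcal H_\tau|\le C\big(r|\partial^2m|+|\partial m|+|m|\big)\le C\big(\tau/r+\tau|\log\tau|\big).
\]
The derivatives $r\partial$ preserve these bounds, and the claim follows. Since $\int\rho^{-1}\le C/\tau$ and $\int\rho\le C$, we conclude from \eqref{error0} that
\begin{equation}\label{error}
\|\rho^2\mathcal H_\tau\|_2\le C\tau^{1/2}.
\end{equation}

\medskip\noindent{\it Step 2: The linear problem.}
The operator $L$ is self-adjoint on $L^2(S_\tau)$ with domain $\mathcal D=H^2\cap H^1_0$. We claim that there is a finite dimensional space $E\subset C_c^\infty(U)$, with orthogonal projection $\pi_E$, such that for all small $\tau$
\begin{equation}\label{adjoint}
\|\rho^{3/2}v\|_{L^2}\le C\big(\|\rho^{3/2}Lv\|_{L^2}+\|\pi_Ev\|_{L^2}\big)\qquad\text{for all }v\in\mathcal D .
\end{equation}

First, consider the parts of the necks where $R\tau\le r\le1/R$. In the coordinates given by $\log r$ and the angle, they lie in the cylinder $\R\times S^1$ and in the strip $\R\times[0,\pi]$. There $\hat g$ and $L$ differ from the flat metric and its Laplacian $\Delta_0$ by $O(1/R)$. For $\eta\in\R$ and $n\in\mathbf Z$, we have $|(i\eta-\frac32)^2-n^2|\ge c(1+\eta^2+n^2)$. So the Fourier transform gives
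\[
\|r^{3/2}v\|_{H^2}\le C\|r^{3/2}\Delta_0v\|_{L^2}
\]
for compactly supported $v$ on the cylinder, or on the strip with zero boundary values. Fix $R$ so large that the same estimate holds for $L$ on these regions. Apply it to $v$ times a cutoff function which equals $1$ for $2R\tau\le r\le1/(2R)$, and bound the commutator by local elliptic estimates. This gives
\begin{equation}\label{cores}
\|\rho^{3/2}v\|_{L^2}\le C\big(\|\rho^{3/2}Lv\|_{L^2}+\|\rho^{3/2}v\|_{L^2(Z_\tau(4R\tau))}+\|\rho^{3/2}v\|_{L^2(O)}\big),
\end{equation}
where $O=S_\tau\setminus Z_\tau(1/(4R))$ is a fixed, relatively compact subset of $S\setminus\{q,q^*\}$.

Now, let $E_1\subset E_2\subset\cdots$ be finite dimensional subspaces of $C_c^\infty(U)$ whose union is dense in $L^2(U)$. If the claim fails, there are $\tau_j\to0$ and $v_j\in\mathcal D$ with
\[
\|\rho^{3/2}v_j\|_{L^2}=1,\qquad \|\rho^{3/2}Lv_j\|_{L^2}+\|\pi_{E_j}v_j\|_{L^2}\to0 .
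\]
By elliptic estimates, a subsequence converges in $L^2_{loc}(S\setminus\{q,q^*\})$ to a Jacobi field of $F$. The limit is orthogonal to every $E_j$, so it vanishes on $U$. By unique continuation, it vanishes everywhere. Hence the last term of \eqref{cores} tends to zero.

Similarly, after scaling the surface by $1/\tau_j$, a subsequence of $\tau_j^{3/2}v_j$ converges in $L^2_{loc}(M)$ to a Jacobi field $\psi$. It vanishes on $\partial M$, and $\rho_M^{3/2}\psi$ is square integrable for the metric $\rho_M^{-2}g_M$. By local estimates $|\psi|\le C\rho_M^{-3/2}$, so $\psi=0$ by Lemma \ref{jacobi}. Hence the middle term of \eqref{cores} also tends to zero. This contradiction proves \eqref{adjoint}.

Given $f\in L^2$, the estimate \eqref{adjoint} shows that $(\rho^{3/2}Lv,\pi_Ev)\mapsto\int fv$ is a well defined functional on a subspace of $L^2\times E$, with norm at most $C\|f\|_0$. By the Riesz theorem on the closure of this subspace, there are $u$ and $e\in E$, depending linearly on $f$, such that
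\[
\int u\,Lv=\int(f+e)v\quad\text{for all }v\in\mathcal D,\qquad \|u\|_0+\|e\|_{L^2}\le C\|f\|_0 .
\]
As $L$ is self-adjoint, $u\in\mathcal D$ and $Lu=f+e$. Write $u=Gf$. Summing the local elliptic estimates, we get
\begin{equation}\label{inverse}
LGf-f\in E,\qquad \|Gf\|_4+\|LGf-f\|_{L^2}\le C\|f\|_2 .
\end{equation}

\medskip\noindent{\it Step 3: The nonlinear problem.}
Let $\mathcal H[u]$ be the mean curvature of $F^0_\tau+u\nu$, where $\nu$ is the Euclidean unit normal of $F^0_\tau$. Then
\[
\rho^2\mathcal H[u]=\rho^2\mathcal H_\tau+Lu+\mathcal Q(u).
\]
By scaling, $\mathcal Q(u)$ is $\rho$ times a smooth function of $\rho^{-1}(u,\nabla u,\nabla^2u)$, which vanishes to second order at $0$ and satisfies uniform bounds. In dimension two, $H^2$ is an algebra which embeds in $L^\infty$. Since $\rho^{3/2}\le C\rho$, it follows that
\[
\|\mathcal Q(u)-\mathcal Q(u')\|_2\le C\big(\|u\|_4+\|u'\|_4\big)\|u-u'\|_4
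\]
when $\|u\|_4$ and $\|u'\|_4$ are small. By \eqref{error} and \eqref{inverse}, the map $u\mapsto-G(\rho^2\mathcal H_\tau+\mathcal Q(u))$ is a contraction of a ball $\{u\in H^4\cap H^1_0:\|u\|_4\le C\tau^{1/2}\}$, for small $\tau$. Its fixed point satisfies $\rho^2\mathcal H[u]=e$, where $e\in E$ has norm $O(\tau^{1/2})$, and
\begin{equation}\label{size}
|u|+|\nabla u|+|\nabla^2u|\le C\tau^{1/2}\rho^{3/2}.
\end{equation}
Let $F_\tau=F^0_\tau+u\nu$. Since $u\in H^4\subset C^{2,1/2}$, Schauder theory shows that $F_\tau$ is smooth and that (ii) holds. Properties (i) and (iii) follow from the construction and \eqref{size}.

\medskip\noindent{\it Step 4: Embeddedness.}
Suppose that, along a sequence $\tau\to0$, two distinct points of $Z_\tau(r_1)$ have the same image. By \eqref{size}, the values of $\rho$ at these points are comparable. If $\rho/\tau$ stays bounded along a subsequence, we scale by $1/\tau$ and contradict the embeddedness of $M$. So $\rho/\tau\to\infty$, and both points lie in the necks. By \eqref{size}, each neck is still mapped injectively, as a graph over its plane. Hence one point lies in the neck over $H$, with coordinates $(x,t)$ and $r^2=x^2+t^2$, and the other lies in the neck over $\{z=0\}$.

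By Young's inequality, $u$ moves each of the two points by at most
\[
C\tau^{1/2}r^{3/2}\le C\tau^{1/4}(\tau+r^2)=o(\tau+r^2).
\]
By \eqref{ends}, we have $m_H^\tau=o(\tau)$ at the first point and $m_P^\tau\le-\tau$ at the second. Computing the height $z$ of the common image from each point, we get
\[
t\sin\phi-o(\tau+r^2)\ \le\ z\ \le\ -sx^2-\tau+o(\tau+r^2).
\]
This is impossible, because $0\le t\le1$ gives $t\sin\phi+sx^2+\tau\ge c(\tau+r^2)$. This proves (iv).
\end{proof}

\subsection{Horn Surgery and Thin Handles}\

Now, we combine the previous lemmas. We lift the boundary slightly, so that part of the contact set reduces to one quadratic contact. Then we insert a handle there, and we restore the remaining contact for later use.

\begin{lem}\label{horn}{\bf (Smooth horn surgery)}
Let $(F,S,D,\iota,T)$ be a touching surface with boundary curve $\gamma$. Let $\theta_0\in\inr T$, and let $T'\subset T\setminus\{\theta_0\}$ be a nonempty finite union of disjoint closed arcs. Let $V$ be a relatively open neighborhood of $I\cup I^*$ in $D$, and let $Y=D\setminus V$. Then, for any $k\in\mathbf N$ and $\eta>0$, there is a touching surface $(F',S',D',\iota',T')$, with boundary curve $\gamma'$, such that the following hold.
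\begin{itemize}
\item[(i)] $D'$ is obtained from $D$ by a modification inside $V$, and $\genus(D')=\genus(D)+1$. In particular $Y\subset D'$. Also $\iota'=\iota$ on $\iota^{-1}(Y)$, and the new double points lie outside $Y$.
\item[(ii)] $\|\gamma'-\gamma\|_{C^k(S^1)}<\eta$ and $\|F'-F\|_{C^k(Y)}<\eta$.
\item[(iii)] $F'(D'\setminus Y)$ lies within $\eta$ of $F(V)$, and the areas of $F'(D')$ and $F(D)$ differ by less than $\eta$.
\item[(iv)] $\inr D'$ contains a nonseparating simple closed curve which misses the double points. Its image lies within $\eta$ of $\gamma(\theta_0)$, and $|A|>1/\eta$ along it.
\end{itemize}
\end{lem}

\begin{proof}
Let $q=\iota(\theta_0)$, and recall \eqref{coords}. Choose $\nu$ so that $\nu(q^*)=\nabla b$. Near $F(q)$, let $a$ be the signed distance to the sheet through $q$, with $\nabla a=\nu(q)$ at $F(q)$. Let $x$ be the linear coordinate, centered at $F(q)$, in the direction of the common tangent line of the two sheets. Define $\phi\in(0,\pi)$ by $\cos\phi=\langle\nu(q),\nu(q^*)\rangle$.

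Choose a smooth function $\beta\ge0$ on $S$, supported in a small neighborhood of $I$, which equals $x^2$ near $q$, and whose zeros on $I$ are exactly $\iota(T')\cup\{q\}$. For small $s>0$, shrink $D$ near $I$ to
\[
D_1=\{b\ge b_0(\theta)+s\beta\}=\{b\ge b_1(\theta)\}.
\]
Here $b_1\ge0$ vanishes exactly on $T'\cup\{\theta_0\}$, and $b_1\to b_0$ smoothly as $s\to0$. Parametrize $\partial D_1$ by $\iota_1$, where $\iota_1(\theta)=(\theta,b_1(\theta))$ near $T$, and $\iota_1=\iota$ elsewhere. Fix $s$ so small that the boundary curve changes by less than $\eta/2$ in $C^k$, and the area changes by less than $\eta/2$. Near $F(q)$, put
\[
z=b-sx^2,\qquad y=\frac{z\cos\phi-a}{\sin\phi}.
\]
Then $dx,dy,dz$ are orthonormal at the origin. Near $q$, the domain $D_1$ is $\{a=0,\ z\ge0\}=H$. Near $q^*$, it is $\{z=-sx^2\}$. Also $\nu(q)=\nu_H$ and $\nu(q^*)=(0,0,1)$. So $F|_{D_1}$ has a quadratic contact at $(q,q^*)$.

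Let $\beta_1(\theta)\ge0$ be a small smooth function which is positive on $T'$, and is supported in a small neighborhood of $T'$. Enlarge $D_1$ to the domains $S_1=\{b\ge b_1-\beta_1\}$ and $S_2=\{b\ge b_1-2\beta_1\}$ in $S$. Let $U$ be a disk with $\overline U\subset\inr S_2\setminus S_1$. Apply Lemma \ref{glue} to $S_2$ and $U$, and let $F_\tau$ be the resulting immersion. Let $D_\tau\subset S'$ be the domains obtained from $D_1\subset S_1$ by inserting the core. Then $F_\tau$ is minimal on $S'$.

Next, apply Lemma \ref{stable} near $\iota(T')$ to the convergence $F_\tau\to F$. We get diffeomorphisms $\Psi_\tau$, which we support in $\inr S'$, away from $Y$ and from $Z_\tau(r_1)$. Let
\[
F'=F_\tau|_{S'},\qquad D'=\Psi_\tau(D_\tau),\qquad \iota'=\Psi_\tau\circ\iota_1 .
\]
We check (ii) of Definition \ref{touch} for small $\tau$. Consider pairs of distinct points of $D'$ with the same image, along a sequence $\tau\to0$. If the images converge to $F(q)$, then both points eventually lie in $Z_\tau(r_1)$, because $q$ and $q^*$ are the only preimages of $F(q)$ in $D_1$. This contradicts Lemma \ref{glue}(iv). Otherwise, as in Remark \ref{stablermk}, the pairs subconverge to some $\{p,p^*\}$ with $p\in\iota(T')$, and they are described by Lemma \ref{stable}. So we have a touching surface with contact set $T'$.

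Near $\theta_0$ we have $\gamma'=F\circ\iota_1$ exactly, by Lemma \ref{glue}(i). Away from $\theta_0$, the curve $\gamma'$ converges smoothly to $F\circ\iota_1$. Together with (ii) and (iii) of Lemma \ref{glue}, this gives (i)--(iii) for small $\tau$. For (iv), take the circle $\{|\zeta-i|=1/2\}$ in the core. It does not separate, since $D_1$ is connected. By \eqref{gauss}, the curvature of $M$ does not vanish on this circle, so $|A|\ge c/\tau$ along its image.
\end{proof}

\section{Minimal Surfaces of Infinite Genus}

In this section, we repeat the surgery infinitely many times. As in \cite{BC}, each surgery is chosen so small that it does not disturb the earlier ones.

\begin{thm}\label{limit}
Let $\gamma_1$ be the boundary curve of a touching surface $(F_1,S_1,D_1,\iota_1,T_1)$, and let $K\subset\inr T_1$ be nonempty, closed and nowhere dense. Then every $C^\infty$ neighborhood of $\gamma_1$ contains an embedding $\gamma$ whose image bounds an embedded minimal surface $\Sigma$ with the following properties.
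\begin{itemize}
\item[(i)] $\Sigma$ has infinite genus.
\item[(ii)] The singular set of $\Sigma$ is $\gamma(K)$. Every neighborhood of a point of $\gamma(K)$ contains a nonseparating simple closed curve of $\Sigma$, and $|A|$ is unbounded in it.
\item[(iii)] $\Sigma$ is the limit, as a varifold and as a current, of compact immersed minimal surfaces whose boundary curves converge smoothly to $\gamma$.
\end{itemize}
\end{thm}

\begin{proof}
Take a sequence $a_k\in K$ each of whose tails is dense in $K$. Suppose that $T_k$ has been chosen, with $K\subset\inr T_k$. Since $K$ is nowhere dense, there is $\theta_k\in\inr T_k\setminus K$ within $1/k$ of $a_k$. Let $T_{k+1}\subset T_k\setminus\{\theta_k\}$ be a finite union of disjoint closed arcs which contains $K$ in its interior, and lies within $1/k$ of $K$.

We construct touching surfaces $(F_k,S_k,D_k,\iota_k,T_k)$ inductively, with boundary curves $\gamma_k$. Given the $k$-th one, let $V_k$ be a union of disjoint thin half-disks and disks in $D_k$, one around each arc of $I_k$ and of $I_k^*$. We take them so thin that the following hold.
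\begin{itemize}
\item $F_k(V_k)$ has area less than $1/k$, and it lies within $1/k$ of $\gamma_k(T_k)$.
\item $\iota_k^{-1}(V_k)$ lies within $1/k$ of $T_k$.
\item If $k\ge2$, then $\overline V_k$ misses $Y_{k-1}$ and the nonseparating curve $\sigma_{k-1}$ produced in the previous step.
\end{itemize}
Here $Y_k=D_k\setminus V_k$. It is a compact connected surface of genus at least $k-1$. Moreover, $F_k|_{Y_k}$ is an embedding whose image misses $\gamma_k(K)$. Apply Lemma \ref{horn} with the data $\theta_k$, $T_{k+1}$, $V_k$, $k$ and $\eta_k$. This gives the next touching surface, and a curve $\sigma_k$ as in (iv) of that lemma.

We let $\eta_k$ decrease so fast that $\sum_{l\ge k}\eta_l<1/k$, and that the following hold.
\begin{itemize}
\item[(a)] The curves $\gamma_l$ converge smoothly to an embedding $\gamma$ in the given neighborhood of $\gamma_1$.
\item[(b)] On each $Y_k$, the maps $F_l$ converge smoothly to an embedding $F$, and $F(Y_k)\cap\gamma(K)=\emptyset$.
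\item[(c)] For $l\ge k$, the areas of $F_l(Y_k)$ and $F_k(Y_k)$ differ by less than $1/k$. The limit $F$ satisfies $|A|\ge k$ on $\sigma_k$.
\end{itemize}
This is possible, because each requirement concerns an open condition on a compact set, and so it only imposes upper bounds on the later $\eta_l$.

The union $Y=\bigcup Y_k$ is a connected, oriented surface with boundary, and it has infinite genus. The map $F:Y\to\R^3\setminus\gamma(K)$ is an injective minimal immersion, and $F(\partial Y)=\gamma(S^1\setminus K)$. By (ii) and (iii) of Lemma \ref{horn} and induction on $l$, the set $F_l(D_l\setminus Y_k)$ lies within $1/k$ of $F_k(V_k)$ for all $l\ge k$. Hence $F(Y\setminus Y_k)$ lies within $C/k$ of $\gamma(K)$. So $F$ is a proper embedding into $\R^3\setminus\gamma(K)$. Therefore $\Sigma=F(\inr Y)$ is properly embedded in the complement of $\Gamma=\gamma(S^1)$, and it is smooth up to the boundary away from $\gamma(K)$.

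By (c) and Lemma \ref{horn}(iii), the area of $F_l(D_l\setminus Y_k)$ is less than $3/k$ for all $l\ge k$. Together with (b), this shows that $\Sigma$ has finite area, and that $F_l(D_l)\to\Sigma$ as varifolds and as currents. In particular, $\partial[\![\Sigma]\!]=\lim[\![\gamma_l]\!]=[\![\Gamma]\!]$.

Finally, $\sigma_k$ does not separate $Y_{k+1}$, so it does not separate $Y$. Its image lies within $C/k$ of $\gamma(a_k)$, and $|A|\ge k$ along it. Every point of $K$ is the limit of a subsequence of the $a_k$, and (ii) follows.
\end{proof}

It remains to find one touching surface. We take a nearly flat horseshoe whose two tips overlap.

\begin{lem}\label{base}
For any $\e>0$, there is a touching surface for which $D$ is a disk in $\inr S$, the set $T$ is one arc, and the boundary curve has total curvature less than $4\pi+\e$.
\end{lem}

\begin{proof}
Let $\zeta=re^{i\vartheta}$, $\vartheta\in\R$, vary in the universal cover $\Lambda$ of $\C\setminus\{0\}$. Fix $0<\omega<\min(\e,1)/10$. Put $a=\sin(\omega/2)$ and $\vartheta_0(r)=\arcsin(a/r)-\omega$, and let
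\[
D_0=\{a\le r\le1,\ \ \vartheta_0(r)\le\vartheta\le2\pi-\vartheta_0(r)\}\subset\Lambda .
\]
Its boundary consists of an outer circular arc of angle $2\pi+\omega$, an inner circular arc of angle $\pi+2\omega$, and two straight segments. The segments are tangent to the inner arc, and they meet the outer arc with exterior angles $(\pi+\omega)/2$. So $\partial D_0$ has total curvature $4\pi+4\omega$.

Let $h=-\frac1{2\pi}(e^{i\omega}\zeta-ia)\log\zeta$, and let $F_0=(\zeta,\re h):\Lambda\to\C\times\R$. Two distinct points of $D_0$ have the same projection to $\C$ exactly when they are $(r,\vartheta)$ and $(r,\vartheta+2\pi)$, with $|\vartheta|\le-\vartheta_0(r)$. The difference of their heights is
\[
\im(e^{i\omega}\zeta)-a=r\sin(\vartheta+\omega)-a .
\]
This affine function has nonzero gradient, and in the given range it vanishes only for $\vartheta=\vartheta_0(r)$. Hence the double points of $F_0|_{D_0}$ are transversal, and they occur only along the segment $\{\vartheta=\vartheta_0(r)\le0\}$.

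Choose a closed subsegment $I$ on which $\vartheta_0<0$ and $r<1$. Then $I^*\subset\inr D_0$. Round off $\partial D_0$, and push it slightly inward except along $I$. This gives a smooth disk $D\subset D_0$ with $D\cap\partial D_0=I$ and $I^*\subset\inr D$, whose boundary has total curvature less than $4\pi+5\omega$. Then $F_0$ and $D$ satisfy (ii) of Definition \ref{touch}. Let $S\subset\Lambda$ be a compact smooth disk containing $D$ in its interior.

For $\delta>0$, the harmonic map
\[
X_\delta=\Big(\zeta-\frac{\delta^2}4\,\overline{\int h'(\zeta)^2\,d\zeta},\ \ \delta\re h\Big):S\to\C\times\R
\]
is a conformal immersion, and so it is minimal. After dividing its last coordinate by $\delta$, it converges smoothly to $F_0$ as $\delta\to0$. Condition (ii) of Definition \ref{touch} is invariant under linear maps of $\R^3$. So, by Lemma \ref{stable} and Remark \ref{stablermk}, $X_\delta$ and $\Psi_\delta(D)$ form a touching surface for small $\delta$. Its boundary curve converges smoothly to the plane curve $\zeta|_{\partial D}$, and the lemma follows.
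\end{proof}

\begin{thm}\label{main}{\bf (Smooth curves may bound minimal surfaces of infinite genus)}
Let $\e>0$, and let $K\subset S^1$ be nonempty, closed and nowhere dense. Then there is a $C^\infty$ embedding $\gamma:S^1\to\R^3$, of total curvature less than $4\pi+\e$, whose image bounds an embedded minimal surface of finite area and infinite genus. The singular set of this surface is exactly $\gamma(K)$, and \emph{(ii)} and \emph{(iii)} of Theorem \ref{limit} hold.
\end{thm}

\begin{proof}
Take the touching surface of Lemma \ref{base}. Since $K$ omits an open arc, we can reparametrize the boundary so that $K\subset\inr T$. Total curvature is continuous in the $C^2$ topology, so the result follows from Theorem \ref{limit}.
\end{proof}

Taking $K$ to be a point, or a Cantor set of positive measure, we get the following.

\begin{cor}\label{fat}
There is a smooth Jordan curve in $\R^3$ which bounds an embedded minimal surface of infinite genus that is smooth up to the boundary except at one point. There is also a smooth Jordan curve which bounds an embedded minimal surface whose singular set has positive length.
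\end{cor}

\begin{rmk}
A touching surface has density $3/2$ along its contact set. By the density estimate of \cite{EWW}, its boundary curve has total curvature at least $4\pi$. So the constant in Lemma \ref{base} cannot be lowered.
\end{rmk}

\section{Applications to Arbitrary Jordan Curves}\label{applications}

In this section, we attach a small copy of the surface of Lemma \ref{base} to a given minimal surface by a thin bridge. The resulting density statement is the counterpart, for smooth curves, of the density of the curves with infinite genus minimizers which is noted in \cite{BC}.

\begin{thm}\label{dense}{\bf (Curves bounding minimal surfaces of infinite genus are dense)}
Every Jordan curve $\gamma_0:S^1\to\R^3$ is a uniform limit of smooth embeddings whose images bound embedded minimal surfaces of finite area and infinite genus.
\end{thm}

\begin{proof}
We may assume that $\gamma_0$ is a smooth embedding. By Theorem \ref{limit}, it suffices to approximate it uniformly by boundary curves of touching surfaces. Remove a thin collar from the surface given by Theorem \ref{HS}. We get a compact embedded minimal surface $\Sigma_0$ which extends across its boundary, and $\partial\Sigma_0$ is as close to $\gamma_0$ as we wish. Let $\mathcal B$ be a small ball centered on $\partial\Sigma_0$, in which $\Sigma_0$ is nearly a flat half-disk.

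Scale and translate the touching surface $(F,S,D,\iota,T)$ of Lemma \ref{base} so that $F(S)\subset\mathcal B\setminus\Sigma_0$. Let $D^+\subset\inr S$ be $D$ with a thin collar added near $I$ only. The set $F(D)$ is a disk in which a boundary arc is identified with an interior arc, so it has no second homology and does not separate $\mathcal B$. Hence there is a smooth embedded arc in $\mathcal B$ which joins $\partial\Sigma_0$ to $F(\partial D\cap\partial D^+)$, and is otherwise disjoint from $\Sigma_0\cup F(D)$. We choose it so that, near each endpoint, it runs in the continuation of the corresponding surface, transversally to the boundary.

Join neighborhoods of $\Sigma_0$ and $D^+$ by an abstract band around an arc $\alpha$, respecting the orientations, and extend the conformal structures over the band. Apply Theorem \ref{mergelyan} with $B=\Sigma_0\sqcup D^+$, mapping $\alpha$ to the arc just chosen. We get minimal immersions $X_j$, which converge in $C^1(B\cup\alpha)$. As they are harmonic, they converge smoothly near $I\cup I^*$. By Lemma \ref{stable} and the argument of Remark \ref{stablermk}, for large $j$ the only double points of $X_j$ on $\Sigma_0\cup\alpha\cup\Psi_j(D)$ are those along $\Psi_j(I)$.

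Fix such a $j$. Since $X_j$ is an immersion near $\alpha$, no new double points appear when we replace $\alpha$ by a sufficiently thin strip and round the corners. The result is a touching surface. Its boundary curve is close to $\partial\Sigma_0$, except for one excursion inside $\mathcal B$. We parametrize this excursion by a short interval. Since $\mathcal B$ is arbitrarily small, the theorem follows.
\end{proof}

\section{Final Remarks}

The lifting of the boundary in Lemma \ref{horn} uses cutoff functions, so our curves are smooth but need not be real analytic. We do not know whether a real analytic Jordan curve in $\R^3$ can bound an embedded minimal surface of finite area and infinite genus.

The Jacobi field $\langle\nu,(1,0,0)\rangle$ of the model $M$ is bounded, vanishes on $\partial M$, and changes sign. So $M$ is unstable, and the surgery adds an unstable handle. By \cite{HS}, a surgery with the properties of Lemma \ref{horn} cannot be carried out among area minimizing surfaces. It would be interesting to decide whether a stable embedded minimal surface with finite area and smooth boundary must have finite genus.

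Finally, all the singular points in this paper lie on the boundary curve, and the construction depends on the freedom to move this curve. Therefore, it says nothing about the interior question of Gulliver and Lawson \cite{GL}, which asks whether a properly embedded minimal surface in a punctured ball extends smoothly across the puncture.

\begin{thebibliography}{EWW}

\bibitem[AFL]{AFL} A. Alarc\'on, F. Forstneri\v c and F. J. L\'opez, \emph{Minimal surfaces from a complex analytic viewpoint}, Springer Monographs in Mathematics, Springer, 2021.

\bibitem[Al]{Al} W. K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. 101 (1975), 418--446.

\bibitem[BK]{BK} J. Bernstein and D. Ketover, \emph{Minimal equatorial fillings}, arXiv:2609.26701.

\bibitem[BC]{BC} T. Bourni and B. Coskunuzer, \emph{Area minimizing surfaces in mean convex $3$-manifolds}, arXiv preprint, January 2012.

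\bibitem[DDH]{DDH} C. De Lellis, G. De Philippis and J. Hirsch, \emph{Nonclassical minimizing surfaces with smooth boundary}, arXiv:1906.09488.

\bibitem[Do]{Do} J. Douglas, \emph{Solution of the problem of Plateau}, Trans. Amer. Math. Soc. 33 (1931), 263--321.

\bibitem[EWW]{EWW} T. Ekholm, B. White and D. Wienholtz, \emph{Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$}, Ann. of Math. 155 (2002), 209--234.

\bibitem[Fl]{Fl} W. H. Fleming, \emph{An example in the problem of least area}, Proc. Amer. Math. Soc. 7 (1956), 1063--1074.

\bibitem[GH]{GH} R. Gulliver and S. Hildebrandt, \emph{Boundary configurations spanning continua of minimal surfaces}, Manuscripta Math. 54 (1986), 323--347.

\bibitem[GL]{GL} R. Gulliver and H. B. Lawson, \emph{The structure of stable minimal hypersurfaces near a singularity}, Proc. Sympos. Pure Math. 44 (1986), 213--237.

\bibitem[HS]{HS} R. Hardt and L. Simon, \emph{Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. 110 (1979), 439--486.

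\bibitem[Ka]{Ka} N. Kapouleas, \emph{Complete constant mean curvature surfaces in Euclidean three-space}, Ann. of Math. 131 (1990), 239--330.

\bibitem[Lo]{Lo} F. J. L\'opez, \emph{The classification of complete minimal surfaces with total curvature greater than $-12\pi$}, Trans. Amer. Math. Soc. 334 (1992), 49--74.

\bibitem[MPP]{MPP} R. Mazzeo, F. Pacard and D. Pollack, \emph{Connected sums of constant mean curvature surfaces in Euclidean $3$ space}, J. Reine Angew. Math. 536 (2001), 115--165.

\bibitem[MR]{MR} S. Montiel and A. Ros, \emph{Schr\"odinger operators associated to a holomorphic map}, Lecture Notes in Math. 1481, Springer, 1991, 147--174.

\bibitem[Ra]{Ra} T. Rad\'o, \emph{On Plateau's problem}, Ann. of Math. 31 (1930), 457--469.

\end{thebibliography}

\end{document}
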